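\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\D}{\Delta}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{remarks}[Theorem]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Vanishing hyperviscosity in the plane]{Vanishing hyperviscosity for Hamilton--Jacobi equations in the plane: uniform gradient bound and optimal rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the limit as $\e\to0$ of the solutions to the fourth order problem
$$
\left\{\begin{array}{rcll}
u_t+\e\D^2u&=&|\n u|^2+f&\text{in }\R^2\times(0,T],\\
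u(\cdot,0)&=&u_0&\text{in }\R^2,
\end{array}\right.
$$
where $u_0$ is an arbitrary Lipschitz function and $f$ is smooth. The equation has no maximum principle. Nevertheless:
\begin{itemize}
\item The gradient is bounded uniformly in $\e$. If $f=0$, it never exceeds an absolute constant times $\|\n u_0\|_\infty$.
\item The solutions converge uniformly to the viscosity solution of the first order equation, with rate $\e^{1/3}$. This rate is exact whenever the limit has a shock, and for $f=0$ it holds uniformly for all times.
\end{itemize}
\end{abstract}

\maketitle

\section{Introduction}

We are concerned with the behavior, as $\e\to0$, of the Cauchy problem
\begin{equation}\label{main}
\left\{\begin{array}{rcll}
u_t+\e\D^2u&=&|\n u|^2+f&\text{in }\R^2\times(0,T],\\
u(\cdot,0)&=&u_0&\text{in }\R^2.
\end{array}\right.
\end{equation}
Here $u_0$ is Lipschitz continuous, and $f\in C^\infty(\R^2\times[0,T])$ is bounded together with all its derivatives. No smallness, decay, periodicity or symmetry is assumed.

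For $\e=0$ the viscosity solution is
\begin{equation}\label{value}
v(x,t)=\max_{\gamma(t)=x}\big\{u_0(\gamma(0))-\mathcal A_0^t(\gamma)\big\},\qquad
\mathcal A_a^b(\gamma)=\int_a^b\Big(\frac{|\dot\gamma|^2}{4}-f(\gamma,s)\Big)ds .
\end{equation}
It is the limit of the second order regularization, in which $\e\D^2u$ is replaced by $-\e\D u$. For that regularization the error is $O(\e^{1/2})$ for general Hamiltonians, see \cite{CL}. In the quadratic case the optimal rate is $\e|\log\e|$, see \cite{CD} and \cite{CG}. These results depend on the maximum principle.

For hyperviscosity much less is known. The closest result is due to Tadmor \cite{Tad}. He proved that hyperviscous approximations of a one-dimensional convex conservation law converge to the entropy solution \emph{provided that they remain uniformly bounded}. For \eqref{main}, this hypothesis is a bound on $\n u$ independent of $\e$. His proof combines compensated compactness with the dissipation of $\int u_x^2$, a quantity that the nonlinear term conserves on the line.

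In the plane $\int|\n u|^2$ is no longer conserved by the nonlinear term, and even solvability for fixed $\e$ is in question. Bellout, Benachour and Titi \cite{BBT} studied $u_t+\D^2u=|\n u|^p$ and obtained short time existence, as well as blow-up for a boundary value problem when $p>2$. Larios and Titi \cite{LT} questioned whether hyperviscosity stabilizes equations of this kind, since it destroys the maximum principle. The same lack of a priori estimates affects the Kuramoto--Sivashinsky equation; see \cite{AMM} for a recent account.

We prove that in the plane the gradient bound holds and that hyperviscosity selects the viscosity solution. Let $F$ be the supremum of the operator norm of $D_x^2f$, and set
\begin{equation}\label{G}
G=\|\n u_0\|_\infty+T\|\n f\|_\infty+\e^{1/4}T^{3/2}F^{9/8}.
\end{equation}

\begin{Theorem}\label{mainthm}
For every $\e>0$, problem \eqref{main} has a unique solution $u^\e$ on $[0,T]$. There is an absolute constant $C$ such that
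\begin{equation}\label{estimates}
|\n u^\e|\le C\,G,\qquad |u^\e-v|\le C\,\e^{1/3}G^{2/3}\qquad\text{in }\R^2\times(0,T].
\end{equation}
Moreover, if $v(\cdot,T)$ fails to be differentiable at some point, then
\begin{equation}\label{optimal}
\liminf_{\e\to0}\ \e^{-1/3}\|u^\e(\cdot,T)-v(\cdot,T)\|_\infty>0 .
\end{equation}
\end{Theorem}

If $f=0$, then $G=\|\n u_0\|_\infty$ and \eqref{estimates} holds for all $t>0$. Notice that the error is proportional to the width $(\e/G)^{1/3}$ of a shock layer, without the logarithm of the second order case.

Section \ref{sec2} contains the local theory and an interior estimate. The proof of Theorem \ref{mainthm} then has two parts.
\begin{itemize}
\item In Section \ref{sec3} we replace the Oleinik inequality $\D v\ge-C/t$ by a bound on the least $\mu$ for which the elliptic equation $\D(u+2V)=V^2-\mu$ has a solution $V$. This threshold obeys an exact monotonicity formula.
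\item In Section \ref{sec4} we deduce that $u$ is regular, at the natural scale, wherever a local average of $u$ is touched from above by a paraboloid. This allows us to compare $u$ with $v$.
\end{itemize}
Section \ref{sec5} extends the result to uniformly continuous data.

\section{Preliminary results}\label{sec2}

The letters $C,c$ denote positive absolute constants, unless a dependence is indicated, and $B_R$ is the disc of radius $R$ centered at the origin. Let $K_t(x)=t^{-1/2}K(t^{-1/4}x)$ be the kernel of $e^{-t\D^2}$. The function $K$ is in the Schwartz class and has integral one.

\begin{Definition}\label{def}
A \emph{solution} to \eqref{main} is a continuous function $u$ on $\R^2\times[0,T]$ such that $\n u$ is bounded and
\begin{equation}\label{duhamel}
u(t)=K_{\e t}*u_0+\int_0^tK_{\e(t-s)}*\big(|\n u|^2+f\big)(s)\,ds .
\end{equation}
\end{Definition}

\begin{Lemma}\label{local}
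Let $\e=1$. Solutions are unique, smooth for $t>0$, and periodic if the data are periodic. There is an absolute constant $t_1\in(0,1]$ with the following property. If $\|\n u_0\|_\infty+T\|\n f\|_\infty\le L$, then the solution exists for $t\le\min\{T,t_1L^{-4/3}\}$, and for these times
$$
|\n u|\le CL,\qquad |D^2u|\le CLt^{-1/4},\qquad
\Big|u-u_0-\int_0^tf\,ds\Big|\le CLt^{1/4}.
$$
\end{Lemma}

\begin{proof}
We have $\|D^jK_t\|_1=C_jt^{-j/4}$ and $\int|x||K_t|=Ct^{1/4}$. Hence the map
$$
q\mapsto K_t*\n u_0+\int_0^t\big(\n K_{t-s}*|q|^2+K_{t-s}*\n f\big)ds
$$
is a contraction of a ball of radius $CL$ in $L^\infty$, as long as $Lt^{3/4}$ is small. This gives existence, uniqueness and the first bound. The other two bounds follow from \eqref{duhamel}. Smoothness follows from the linear theory \cite{Sol}.
\end{proof}

We will use the following classical properties of \eqref{value}, see \cite{CS}. With $L$ as above, $v(\cdot,t)$ is $L$-Lipschitz, and it is semiconvex for $t>0$. The equation $v_t-f=|\n v|^2$ holds almost everywhere. Maximizers are smooth and have speed at most $2L$. Finally,
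\begin{equation}\label{dpp}
v(\gamma(b),b)\ge v(\gamma(a),a)-\mathcal A_a^b(\gamma)
\end{equation}
for every curve $\gamma$, with equality along maximizers.

The next lemma expresses that the $L^2$ norm is subcritical in the plane.

\begin{Lemma}\label{interior}
Let $0<\tau\le1$, and let $z$ be a smooth solution to $z_t+\D^2z=|\n z|^2+h$ in $B_{3/2}\times[-\tau,0]$. Assume that $|h|\le A$ and that $\|z(t)\|_{L^2(B_{3/2})}\le A$ for all $t$. Then
$$
\int_{-\tau}^0\int_{B_{5/4}}|\n z|^3\le C(A),\qquad\text{and}\qquad
|z|+|\n z|\le C(A,\tau)\ \text{ in }B_1\times\{0\}.
$$
\end{Lemma}

\begin{proof}
Here the constants depend on $A$. Take $\zeta\in C_0^\infty(B_{3/2})$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{5/4}$. Set $w=\zeta^4z$ and $X=\|\zeta^4\D z\|_2$. Then
$$
\|\zeta^2\n z\|_2^2=-\int\zeta^4z\D z+\frac12\int z^2\D(\zeta^4)\le C(1+X).
$$
It follows that $\|\D w\|_2\le C(1+X)$ and
$$
\int\D z\,\D(\zeta^8z)\ge X^2-C(1+X)^{3/2}.
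$$
By Agmon's inequality $\|w\|_\infty^2\le C\|w\|_2\|\D w\|_2$, we also have
$$
\int\zeta^8|z||\n z|^2\le\|w\|_\infty\|\zeta^2\n z\|_2^2\le C(1+X)^{3/2}.
$$
Testing the equation with $\zeta^8z$ therefore gives $\frac{d}{dt}\|w\|_2^2+X^2\le C$. The first assertion now follows from the Gagliardo--Nirenberg inequality $\|\n w\|_3^3\le C\|w\|_2\|\D w\|_2^2$.

For the second one we use the interior estimate of \cite{Sol},
$$
\|z\|_{W^{4,1}_q(Q')}\le C(q,Q,Q')\big(\|z_t+\D^2z\|_{L^q(Q)}+\|z\|_{L^q(Q)}\big),\qquad1<q<\infty,
$$
where the cylinder $Q'\subset Q$ stays away from the parabolic boundary of $Q$. In two space dimensions, the $W_q^{4,1}$ norm controls $z$ and $\n z$ in $L^p$ if $0\le\frac1q-\frac1p<\frac12$, the case $p=\infty$ included; see \cite{BIN}. Taking $q=3/2$, we bound $z$ and $\n z$ in $L^5$ on a smaller cylinder. Taking then $q=5/2$, we bound them in $L^\infty$.
\end{proof}

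\section{One-sided estimate}\label{sec3}

Throughout this section $\T$ is a flat two-dimensional square torus of arbitrary size. For $w\in C^\infty(\T)$ we define
\begin{equation}\label{mu}
\mu(w)=\inf_{V\in C^\infty(\T)}\ \max_{\T}\,\big(V^2-2\D V-\D w\big).
\end{equation}
Integration over $\T$ shows that $\mu(w)\ge0$. Clearly $|\mu(w)-\mu(\tilde w)|\le\|\D(w-\tilde w)\|_\infty$.

The number $\mu(w)$ is a solvability threshold of the type studied in \cite{KW}. As in \cite{CR}, the linearized operator at the threshold has first eigenvalue zero.

\begin{Lemma}\label{threshold}
There exist $V,\chi\in C^\infty(\T)$, with $\chi>0$ and $\int_\T\chi=1$, such that
\begin{equation}\label{system}
\D(w+2V)=V^2-\mu(w),\qquad \D\chi=V\chi .
\end{equation}
Moreover, for all $\tilde w\in C^\infty(\T)$,
\begin{equation}\label{subgradient}
\mu(\tilde w)\ge\mu(w)-\int_\T\chi\,\D(\tilde w-w).
\end{equation}
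\end{Lemma}

\begin{proof}
Let $\nu>\mu(w)$. By \eqref{mu}, the equation $-2\D V+V^2=\D w+\nu$ has a subsolution, and large constants are supersolutions. Monotone iteration yields a smooth solution $V_\nu$. Since $\int V_\nu^2=\nu|\T|$, both $V_\nu$ and $\D V_\nu$ stay bounded in $L^1$ as $\nu\downarrow\mu(w)$. The Green function of $\T$ belongs to every $L^q$ with $q<\infty$. Thus $V_\nu$ is bounded in these spaces, and then in every $C^k$. A subsequence converges to a solution $V$ of the first equation in \eqref{system}.

Let $\lambda$ be the first eigenvalue of $-\D+V$, and let $\chi>0$ be its eigenfunction with integral one. For $V_\delta=V+\delta\chi$ we have
$$
V_\delta^2-2\D V_\delta-\D w=\mu(w)+2\delta\lambda\chi+\delta^2\chi^2 .
$$
If $\lambda\ne0$, a small $\delta$ with $\delta\lambda<0$ contradicts \eqref{mu}. Hence $\lambda=0$.

Finally, for any $\tilde V$,
$$
\max_\T\big(\tilde V^2-2\D\tilde V-\D\tilde w\big)\ge\int\chi\,(\tilde V^2-2V\tilde V-\D\tilde w)\ge-\int\chi\,(V^2+\D\tilde w).
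$$
Both inequalities are equalities for $(\tilde V,\tilde w)=(V,w)$, and \eqref{subgradient} follows.
\end{proof}

We now differentiate $\mu$ along the flow by means of the eigenfunction $\chi$, in the manner of Perelman's $\lambda$-functional \cite{Per}. The weight $\chi$ plays the role that the positive adjoint solution has for second order regularizations in \cite{LinT} and \cite{Ev}.

\begin{Theorem}\label{oleinik}
Let $u$ be a smooth solution to $u_t+\D^2u=|\n u|^2+f$ in $\T\times(0,T]$, and set $\mu(t)=\mu(u(t))$. Let $V,\chi$ be given by Lemma \ref{threshold} for $w=u(t)$, and write $U=u+2V$. Then, for almost every $t$,
\begin{equation}\label{formula}
\mu'(t)=-2\int_\T\chi\,\Big(|D^2U|^2+2|D^2V|^2-(\D V)^2\Big)-\int_\T\chi\,\D f .
\end{equation}
Moreover, with $C$ independent of $u$ and of $\T$,
\begin{equation}\label{decay}
\mu(t)\le C\Big(\frac1t+\sqrt F\Big),\qquad 0<t\le T.
\end{equation}
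\end{Theorem}

\begin{proof}
Write $\av{\phi}=\int_\T\chi\phi$ and $g=\n\log\chi$. From $\D\chi=V\chi$ we get
\begin{equation}\label{ibp}
\av{\D\phi}=\av{V\phi}=-\av{g\cdot\n\phi}\qquad\text{for all }\phi\in C^\infty(\T).
\end{equation}

{\bf First step: the identity.}
The function $\mu(t)$ is locally Lipschitz. At a point of differentiability, \eqref{subgradient} gives
$$
\mu'=-\av{\D u_t}=\av{V\D^2u}-\av{V|\n u|^2}-\av{\D f}.
$$
Since $\n\D U=2V\n V$, Bochner's formula and \eqref{ibp} give
$$
\av{V|\n U|^2}=\av{\D|\n U|^2}=2\av{|D^2U|^2}+4\av{V\n U\cdot\n V}.
$$
When we expand $|\n u|^2=|\n U-2\n V|^2$, the mixed terms cancel. Thus
\begin{equation}\label{nonlinear}
\av{V|\n u|^2}=2\av{|D^2U|^2}+4\av{V|\n V|^2}.
\end{equation}
On the other hand, $\D^2u=\D(V^2)-2\D^2V$, and pointwise
$$
\D^2(V^2)-2V\D^2V=4\D|\n V|^2-4|D^2V|^2+2(\D V)^2 .
$$
Applying \eqref{ibp} twice, we obtain
\begin{equation}\label{linear}
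\av{V\D^2u}=4\av{V|\n V|^2}-\av{4|D^2V|^2-2(\D V)^2}.
\end{equation}
The cubic terms in \eqref{nonlinear} and \eqref{linear} coincide, and \eqref{formula} follows.

{\bf Second step: coercivity.}
Let $E=D^2V-\frac12(\D V)I$. In dimension two, $2|D^2V|^2-(\D V)^2=2|E|^2$. Hence
$$
\mu'\le-2\mathcal D+2F,\qquad\text{where }\mathcal D=\av{|D^2U|^2+|E|^2}.
$$
We claim that $\mu^2\le C\mathcal D$. Set $\sigma=\av{V^2}^{1/2}$. As $\operatorname{div}g=V-|g|^2$, Bochner's formula and \eqref{ibp} yield
$$
\tfrac12\av{(V-|g|^2)^2}\le\av{|Dg|^2}=\av{\tfrac12\D|g|^2-g\cdot\n\operatorname{div}g}=\sigma^2-\tfrac12\av{V|g|^2}.
$$
Therefore $\av{|g|^4}\le\sigma^2+\av{V|g|^2}$, and so $\av{|g|^4}+\av{|Dg|^2}\le C\sigma^2$. In particular the matrix $Q=D^2\chi/\chi=Dg+g\otimes g$ satisfies $\av{|Q|^2}\le C\sigma^2$.

Integrating by parts,
$$
\av{Q:E}=\av{\partial_i\partial_jE_{ij}}=\tfrac12\av{\D^2V}=\tfrac12\av{V\D V}.
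$$
Since $\av V=0$, we also have $\av{V^3}=\av{V\D U}$. Consequently
$$
\av{|\n V|^2}=\tfrac12\av{\D(V^2)}-\av{V\D V}=\tfrac12\av{V\D U}-2\av{Q:E}\le C\sigma\mathcal D^{1/2}.
$$
Now \eqref{ibp} with $\phi=V$ gives
$$
\sigma^4\le\av{|g|^2}\av{|\n V|^2}\le C\sigma^2\mathcal D^{1/2}.
$$
Thus $\mu=\sigma^2-\av{\D U}\le C\mathcal D^{1/2}$, as claimed.

We have shown that $\mu'\le-c\mu^2+2F$. Comparison with the supersolution $(ct)^{-1}+(2F/c)^{1/2}$ gives \eqref{decay}.
\end{proof}

\section{Convergence result}\label{sec4}

Let $\eta$ be the radial mollifier of integral one which is a multiple of $e^{-1/(1-|y|^2)}$ in $B_1$ and vanishes outside. Set $\eta_r=r^{-2}\eta(\cdot/r)$. Notice that $\int_{B_1}|\n\D\eta|^2/\eta<\infty$.

\subsection{Regularity at a contact point}
We first show that the elliptic equation in \eqref{system} implies a weak Harnack inequality.

\begin{Lemma}\label{harnack}
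Let $z,V\in C^\infty(\R^2)$ satisfy $\D(z+2V)=V^2-\mu$, with a constant $\mu\in[0,M]$. Assume that $\eta*z\le M$ in $B_6$ and $\eta*z(0)\ge-M$. Then $\|z\|_{L^2(B_2)}\le C(M)$.
\end{Lemma}

\begin{proof}
The constants below depend on $M$. Put
$$
d=M-\eta*z,\qquad\bar V=\eta*V,\qquad W=\eta*V^2,\qquad Y=d-2\bar V.
$$
Then $d\ge0$ in $B_6$, $\bar V^2\le W$ and $\D Y=\mu-W$. The function $\psi=(36-|x|^2)_+^4$ satisfies
$$
\D\psi=64(36-|x|^2)_+^2(|x|^2-9).
$$
Hence $(\D\psi)^2\le C\psi$, and $\D\psi\ge0$ outside $B_3$. For $J=\int\psi W$ we get
$$
J=\mu\int\psi-\int d\,\D\psi+2\int\bar V\D\psi\le C+C\int_{B_3}d+C\sqrt J .
$$
As $\eta*\psi\ge c$ in $B_6$, we have $\|V\|^2_{L^2(B_6)}\le CJ$, and so $|\bar V|\le C\sqrt J$ in $B_5$. Since $\D Y\le M$, the mean of $Y$ over $B_3$ is at most $Y(0)+C$. Together with $d(0)\le2M$, this gives $\int_{B_3}d\le C+C\sqrt J$. We conclude that $J\le C$ and $\|Y\|_{L^1(B_3)}\le C$.

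Let $\Phi=\frac1{2\pi}\log|x|$ and $H=\Phi-\eta*\Phi$. Then $H\in L^2$, it is supported in $\overline B_1$, and $\D H=\delta_0-\eta$. The function $Z=z+2V$ satisfies $\eta*Z=M-Y$ and
$$
Z=\eta*\eta*Z+(H+\eta*H)*\D Z .
$$
Hence $\|Z\|_{L^2(B_2)}\le C\|\eta*Z\|_{L^1(B_3)}+C\|\D Z\|_{L^1(B_4)}\le C$. Since $V$ is bounded in $L^2(B_6)$, the lemma follows.
\end{proof}

In the next two propositions, $\e=1$, the data are periodic, and $u$ is a solution on $[0,T]$. Let $S\le T$. We call a positive function $r\in C^1((0,S])$ an \emph{admissible radius} if
\begin{equation}\label{admissible}
|(r^4)'|\le\tfrac12,\qquad r^4\le\tfrac t2,\qquad Fr^8\le1 .
\end{equation}
The corresponding average of $u$ is
$$
m(x,t)=\int\eta(y)\,u(x+r(t)y,t)\,dy .
$$

Given a smooth curve $\gamma$, put $P=-\dot\gamma/2$, and let $b(t)$ satisfy $\dot b=f(\gamma,t)-|P|^2$. In the frame moving with $\gamma$, the function
$$
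\tilde u(y,t)=u(\gamma(t)+y,t)-b(t)-P(t)\cdot y
$$
solves
\begin{equation}\label{frame}
\tilde u_t+\D^2\tilde u=|\n\tilde u|^2+h,\qquad h=f(\gamma+y,t)-f(\gamma,t)-\dot P\cdot y .
\end{equation}
Its average is $\tilde m(y,t)=m(\gamma(t)+y,t)-b(t)-P(t)\cdot y$.

\begin{Proposition}\label{contact}
Let $r$ be admissible, $0<t_0\le S$ and $r_0=r(t_0)$. Assume that $\tilde m(0,t_0)\ge-Mr_0^{-2}$, and that
$$
\tilde m\le Mr_0^{-2},\qquad|h|\le Mr_0^{-6}\qquad\text{in }B_{8r_0}\times[t_0-r_0^4,t_0].
$$
Then $r_0^2|\tilde u|+r_0^3|\n\tilde u|\le C(M)$ in $B_{r_0}\times\{t_0\}$.
\end{Proposition}

\begin{proof}
The constants below depend on $M$. For $-1\le s\le0$ set
$$
z(y,s)=r_0^2\,\tilde u(r_0y,t_0+r_0^4s),\qquad\rho(s)=r(t_0+r_0^4s)/r_0 .
$$
Then $z$ solves \eqref{frame} with a source bounded by $M$ in $B_8$, and $\eta_{\rho(s)}*z(\cdot,s)\le M$ in $B_8$. By \eqref{admissible}, $\frac34\le\rho\le\frac54$ and $|\dot\rho|\le1$. By Lemma \ref{threshold} and \eqref{decay}, for each $s$ there are a smooth $V$ and a constant $\mu$ such that
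$$
\D(z+2V)=V^2-\mu,\qquad0\le\mu\le Cr_0^4\big(2/t_0+\sqrt F\big)\le C .
$$

Let $a(s)=\eta_{\rho(s)}*z(0,s)$, so that $a(0)\ge-M$. Let $\tau\in(0,1]$ be the largest number such that $a\ge-M-1$ on $[-\tau,0]$. For $s$ in this interval, Lemma \ref{harnack} applies to $\rho^2z(\rho\,\cdot,s)$ and $\rho^2V(\rho\,\cdot)$. It gives $\|z(s)\|_{L^2(B_{3/2})}\le C$. Using the equation, and moving $\D^2$ onto $\eta_\rho$, we get
$$
a'(s)\le C+C\int_{B_{5/4}}|\n z|^2\qquad\text{on }[-\tau,0].
$$
The first assertion of Lemma \ref{interior} and H\"older's inequality now yield $a(0)-a(-\tau)\le C\tau^{1/3}$. If $\tau<1$, the left hand side is at least $1$. In either case $\tau\ge c$. We conclude by the second assertion of Lemma \ref{interior}, applied on $[-c,0]$.
\end{proof}

\subsection{Comparison with the viscosity solution}

\begin{Proposition}\label{apriori}
If $G\le1$, then $|u-v|+|\n u|\le C$ in $\R^2\times(0,T]$.
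\end{Proposition}

\begin{proof}
For $t\le t_1$ the result follows from Lemma \ref{local} and from $0\le v_t-f\le1$. We may thus assume that $T>t_1$. Then $G\le1$ implies
$$
\|\n f\|_\infty+F\le C,\qquad TF^{3/4}\le1 .
$$
Fix $S\in(t_1,T]$ and choose the radius
\begin{equation}\label{radius}
r(t)=\Big(\frac2t+\frac2{S+1-t}+\sqrt F\Big)^{-1/4},\qquad0<t\le S.
\end{equation}
It is admissible, and $r\le1$ for $t\le t_1$. Therefore
\begin{equation}\label{start}
\int_{t_1}^Sr^{-6}dt\le C,\qquad\text{and}\qquad|m-v|\le C_1\ \text{ for }0<t\le t_1,
\end{equation}
where $C_1$ is absolute. We proceed in four steps.

{\bf First step: the derivative of $m$ along a curve.}
Let $\gamma$ be smooth and $p(y)=\n u(\gamma+ry,t)+\dot\gamma/2$. Since $\int y\,\eta=\int\n\D\eta=0$, the equation gives
\begin{align*}
\frac{d}{dt}m(\gamma,t)+\frac{|\dot\gamma|^2}4-f(\gamma,t)
={}&\int\eta|p|^2+\int\big(\dot r\,\eta\,y+r^{-3}\n\D\eta\big)\cdot p\\
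&+\int\eta\,\big(f(\gamma+ry,t)-f(\gamma,t)\big).
\end{align*}
By \eqref{admissible}, $|\dot r|\le r^{-3}$, and the last integral is at most $Fr^2\le r^{-6}$ in absolute value. Young's inequality leads to
\begin{equation}\label{curve}
-Cr^{-6}\le\frac{d}{dt}m(\gamma,t)+\frac{|\dot\gamma|^2}4-f(\gamma,t)\le2\int\eta|p|^2+Cr^{-6}.
\end{equation}

{\bf Second step: the lower bound for $m$.}
Let $\gamma$ be a maximizer for $v(x,S)$. We integrate the first inequality in \eqref{curve} over $[t_1,S]$. By \eqref{start} and the equality case of \eqref{dpp},
$$
m(x,S)\ge v(\gamma(t_1),t_1)-\mathcal A_{t_1}^S(\gamma)-C=v(x,S)-C .
$$

{\bf Third step: the upper bound for $m$.}
Fix $x_*\in\R^2$ and define
$$
\psi(x)=v(x_*,S)+1+\frac{|x-x_*|^2}{4},\qquad
\varphi(x,t)=\min_{\gamma(t)=x}\big\{\psi(\gamma(S))+\mathcal A_t^S(\gamma)\big\}.
$$
As $v(\cdot,S)$ is $1$-Lipschitz, $\psi\ge v(\cdot,S)$. Hence $\varphi\ge v$, by \eqref{dpp}. The function $\varphi$ is continuous and tends to $+\infty$ as $|x|\to\infty$, uniformly in $t\in[0,S]$. Set
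$$
k(t)=C_1+1+\Lambda\int_{t_1}^{\max\{t,t_1\}}r^{-6}ds .
$$
We claim that $m<\varphi+k$ in $\R^2\times(0,S]$ if the absolute constant $\Lambda$ is large.

This is true for $t\le t_1$, by \eqref{start}. If it fails later, then, $m$ being bounded, there is a first time $t_0\in(t_1,S]$ at which equality holds, say at $x_0$. Let $\gamma$ be a minimizer for $\varphi(x_0,t_0)$. With $P=-\dot\gamma/2$, it satisfies
\begin{equation}\label{EL}
\dot P=\n f(\gamma,t),\qquad P(S)=\n\psi(\gamma(S)).
\end{equation}
We extend $\gamma$ to $[0,S]$ by this differential equation. (If $t_0=S$, we define $\gamma$ by \eqref{EL} and $\gamma(S)=x_0$.) Put
$$
r_0=r(t_0),\qquad\delta=r_0^4,\qquad b(t)=\psi(\gamma(S))+\mathcal A_t^S(\gamma)+k(t_0).
$$
Then $\dot b=f(\gamma,t)-|P|^2$.

For $t\le t_0$ and $y\in\R^2$, we use $\gamma(s)+\theta(s)y$, with $\theta(s)=(1-(s-t)/\delta)_+$, as a competitor for $\varphi(\gamma(t)+y,t)$. By \eqref{EL}, the terms of first order in $y$ add up to $P(t)\cdot y$. The remainder is at most
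$$
\Big(\frac{\theta(S)^2}4+\frac1{4\delta}+\frac{F\delta}2\Big)|y|^2\le\frac{|y|^2}{\delta}.
$$
Indeed, $F\delta^2\le1$; and if $\theta(S)\ne0$, then $2\delta\le S+1-t_0<1+\delta$, so that $\delta<1$. Since $m\le\varphi+k$ up to time $t_0$, we obtain
\begin{equation}\label{touch}
\tilde m(y,t)\le k(t)-k(t_0)+r_0^{-4}|y|^2\quad\text{for }0<t\le t_0,\qquad\tilde m(0,t_0)=0 .
\end{equation}

Now $k$ is nondecreasing, and $|h|\le\frac12F|y|^2$ by \eqref{EL}. Thus Proposition \ref{contact} applies with $M=64$, whatever the value of $\Lambda$. At time $t_0$ it gives $|p(y)|=|\n\tilde u(r_0y,t_0)|\le Cr_0^{-3}$ for $|y|<1$. The second inequality in \eqref{curve} then becomes
$$
\partial_t\tilde m(0,t_0)\le C_2\,r_0^{-6},
$$
with $C_2$ absolute. But \eqref{touch} forces $\partial_t\tilde m(0,t_0)\ge k'(t_0)=\Lambda r_0^{-6}$. The choice $\Lambda=C_2+1$ gives a contradiction and proves the claim.

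Evaluating the claim at $(x_*,S)$ and using \eqref{start}, we get $m(x_*,S)\le v(x_*,S)+C$.

{\bf Fourth step: pointwise bounds.}
Since $S$ is arbitrary, the previous steps and the estimate for $t\le t_1$ show that
$$
|\eta_{\bar r(t)}*u(\cdot,t)-v(\cdot,t)|\le C\quad\text{for }0<t\le T,\qquad
\bar r(t)=\Big(\frac2t+2+\sqrt F\Big)^{-1/4}.
$$
The radius $\bar r$ is admissible, and $c\le\bar r\le1$ for $t\ge t_1$. Given $x_0$ and $t_0\ge t_1$, take
$$
\gamma\equiv x_0,\qquad b(t)=v(x_0,t_0)+\int_{t_0}^tf(x_0,s)\,ds .
$$
We have $|\n v|\le1$, $|v_t-f|\le1$ and $|\n f|\le C$. Hence Proposition \ref{contact} applies, with the radius $\bar r$ and an absolute $M$. It gives $|u-v|+|\n u|\le C$ at $(x_0,t_0)$.
\end{proof}

{\bf Proof of Theorem \ref{mainthm}.}
If $G=0$, then $u^\e=v$ is independent of $x$. Otherwise let $\ell=(\e/G)^{1/3}$. The change of variables
$$
u(x,t)=G\ell\;\hat u\Big(\frac x\ell,\frac{Gt}\ell\Big),\qquad f(x,t)=G^2\hat f\Big(\frac x\ell,\frac{Gt}\ell\Big)
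$$
reduces the problem to $\e=G=1$, and $G\ell=\e^{1/3}G^{2/3}$. Uniqueness is contained in Lemma \ref{local}.

Assume first that the data are periodic. Proposition \ref{apriori} bounds $\n u$ on every interval of existence $[0,T']\subset[0,T]$. By Lemma \ref{local}, the solution extends by time steps of fixed length until it reaches $T$, and \eqref{estimates} holds.

For general data, replace $u_0$ and $f(\cdot,t)$ by their compositions with
$$
\pi_n(x)=n\big(\sin(x_1/n),\sin(x_2/n)\big).
$$
These data are periodic and converge locally uniformly to $u_0$ and $f$. The corresponding quantities \eqref{G} satisfy $\limsup G_n\le G$. Since maximizers have bounded speed, the value functions $v_n$ converge locally uniformly to $v$. The solutions $u_n$ have uniformly bounded gradients. By Lemma \ref{local}, applied with arbitrary initial times, they are equicontinuous, and $D^2u_n(\cdot,t)$ is bounded uniformly in $n$ for each $t>0$. So a subsequence converges locally uniformly, and the gradients converge pointwise for $t>0$. By dominated convergence the limit satisfies \eqref{duhamel}, and it inherits \eqref{estimates}.

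It remains to prove \eqref{optimal}. Suppose that the semiconvex function $v(\cdot,T)$ is not differentiable at $x_0$. Then there are a unit vector $e$ and $\kappa>0$ such that
$$
v(x_0+se,T)+v(x_0-se,T)-2v(x_0,T)\ge\kappa s\qquad\text{for small }s>0.
$$
In this case $G$ has a positive limit as $\e\to0$. The gradient bound and Lemma \ref{local} give $|D^2u^\e|\le CG/\ell$ for $t\ge\ell/G$. Thus $|D^2u^\e(\cdot,T)|\le C'\e^{-1/3}$ for small $\e$, with $C'$ depending on the data. Comparing second differences,
$$
4\|u^\e(\cdot,T)-v(\cdot,T)\|_\infty\ge\kappa s-C'\e^{-1/3}s^2 .
$$
The choice $s=\kappa\e^{1/3}/(2C')$ ends the proof. \qed

\medskip

The theorem has the following form for the Burgers system.

\begin{Corollary}
The fields $\mathbf w^\e=-2\n u^\e$ solve
$$
\mathbf w_t+(\mathbf w\cdot\n)\mathbf w+\e\D^2\mathbf w=-2\n f ,
$$
and they converge to $-2\n v$ in $L^q_{loc}(\R^2\times[0,T])$ for all $q<\infty$. If $f=0$, then $\|\mathbf w^\e(t)\|_\infty\le C\|\mathbf w^\e(0)\|_\infty$ for all $t>0$ and $\e>0$.
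\end{Corollary}

\begin{proof}
Only the convergence needs an argument. By \eqref{estimates}, $\n u^\e$ converges weakly-$*$ to $\n v$. Moreover, in the sense of distributions,
$$
|\n u^\e|^2=u_t^\e+\e\D^2u^\e-f\to v_t-f=|\n v|^2 .
$$
As the gradients are uniformly bounded, they converge in $L^2_{loc}$, and hence in $L^q_{loc}$.
\end{proof}

\section{Convergence for data that are only uniformly continuous}\label{sec5}

Let now $f=0$, and let $u_0$ be uniformly continuous, with modulus
$$
\omega(\ell)=\sup_{|x-y|\le\ell}|u_0(x)-u_0(y)| .
$$
Formula \eqref{value} reduces to $v(x,t)=\max_y\{u_0(y)-|x-y|^2/(4t)\}$. In Definition \ref{def} we ask only that $t^{1/4}\n u$ be bounded on bounded time intervals.

\begin{Theorem}\label{rough}
Problem \eqref{main} has a unique global solution $u^\e$, and
$$
\sup_{\R^2\times(0,\infty)}|u^\e-v|\le C\inf_{\ell>0}\Big(\omega(\ell)+\frac\e{\ell^2}\Big).
$$
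In particular, $u^\e\to v$ uniformly, and $\|u^\e\|_\infty\le C\|u_0\|_\infty$.
\end{Theorem}

\begin{proof}
We may assume that $u_0$ is not constant. Since $\omega$ is continuous and nondecreasing, there is $\ell$ with $\omega(\ell)=\e\ell^{-2}$, and this common value does not exceed the infimum in the statement. After the change of variables $u=\e\ell^{-2}\hat u(x/\ell,\e t/\ell^4)$, we have $\e=1$ and
$$
|u_0(x)-u_0(y)|\le1+|x-y| .
$$
We must show that $|u-v|\le C$.

For $t\le1$ we have $|\n K_t*u_0|\le Ct^{-1/4}$, $|K_t*u_0-u_0|\le C$ and $0\le v-u_0\le2$. Since $\int_0^t(t-s)^{-1/4}s^{-1/2}ds=Ct^{1/4}$, the contraction argument of Lemma \ref{local} works with the norm $\sup_tt^{1/4}\|\n u(t)\|_\infty$. It gives uniqueness, and a solution up to an absolute time $t_2\le1$ such that
$$
|u-v|\le C\ \text{ for }t\le t_2,\qquad|\n u(\cdot,t_2)|\le C.
$$
By Theorem \ref{mainthm}, $u$ continues for all times and stays within $C$ of the viscosity solution issued from $u(\cdot,t_2)$. The latter stays within $C$ of $v$, because \eqref{value} defines a semigroup of contractions for the uniform norm.
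\end{proof}

\begin{remarks}
\
\begin{enumerate}
\item If $\omega(\ell)\le\ell^\alpha$ with $0<\alpha\le1$, Theorem \ref{rough} gives the rate $\e^{\alpha/(2+\alpha)}$. It is attained for $u_0=|x_1|^\alpha$. Indeed, by scaling, $\sup|u^\e-v|=c_\alpha\e^{\alpha/(2+\alpha)}$. The constant $c_\alpha$ is positive because, for $t>0$, $u^\e$ is smooth while $v$ has a corner on $\{x_1=0\}$.

\item The results include the one-dimensional case, by taking data independent of $x_2$. They do not cover higher dimensions, where the term $2|D^2V|^2-(\D V)^2$ in \eqref{formula} has no sign. Nor do they cover general convex Hamiltonians, since the cancellation between \eqref{nonlinear} and \eqref{linear} uses the exact form of $|\n u|^2$.
\end{enumerate}
\end{remarks}

\end{document}
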